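\documentclass[reqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bQp}{\overline{\Q}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}{\mathbf r}
\newcommand{\bs}{\mathbf s}
\newcommand{\ho}{\mathbin{\widehat\otimes}}
\newcommand{\BdR}{B^+_{\mathrm{dR}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
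\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{rem}[theorem]{Remark}

\begin{document}
\title{Invariant norms and $p$-adic Arthur parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract} -- Let $L$ be a finite extension of $\Q_p$ and let
$G$ be $\GL_n$, $\Sp_{2n}$ or $\SO_{2n+1}$, with $p$ large in terms of $n$.
We prove that the irreducible locally algebraic representations of $G(L)$
attached to potentially crystalline Arthur parameters have invariant norms,
for all weights and all inertial types. This contains the difficult direction
of the Breuil--Schneider conjecture for generic potentially crystalline
parameters, and extends it to classical groups and to non-generic
representations. The main step shows that self-dual potentially crystalline
representations are $p$-adic limits of automorphic ones of the same weight and
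type.

\tableofcontents

\section{Introduction}

Let $p$ be a prime and $L$ a finite extension of $\Q_p$. Representations have
coefficients in $\bQp$, and $\eps$ is the cyclotomic character, of Hodge--Tate
weight $-1$. Consider an $n$-dimensional Frobenius-semisimple Weil--Deligne
representation $W$ of $L$ and, for each $\sigma:L\hookrightarrow\bQp$, integers
$h_{\sigma,1}<\dots<h_{\sigma,n}$. Breuil and Schneider attach to these data a
smooth representation $\pi$ and an algebraic representation $V$ of $\GL_n(L)$.

\begin{conj}[\cite{BS}, Conjecture 4.3]\label{conj}
The following are equivalent:

(i) $\pi\otimes V$ has an invariant norm;

(ii) $W$ and the $h_{\sigma,i}$ come from an admissible filtered module, that
is, from a de Rham representation of $G_L=\Gal(\overline L/L)$.
\end{conj}

The main known results are these:
\begin{itemize}
\item[--] (i) implies (ii), and (ii) is equivalent to a list of inequalities,
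namely Emerton's condition (Hu \cite{Hu});
\item[--] (ii) implies (i) if $W$ is indecomposable, and the analogue holds for
discrete series of any reductive group (Sorensen \cite{So});
\item[--] (ii) implies (i) if $p\nmid 2n$, $\pi$ is generic, and the Galois
representation lies on an \emph{automorphic component} of its deformation ring
(\cite{CEGGPS}, \cite{Py}); this hypothesis is known in special cases, mainly
of small weight;
\item[--] local methods treat $\GL_2(\Q_p)$ (\cite{BB}), and tame types or
small weights for $\GL_2(L)$ and some other groups (\cite{Vi}, \cite{AKS},
\cite{GK}).
\end{itemize}

In this article we construct norms in arbitrary weight, with no hypothesis on
components. We also go beyond Conjecture \ref{conj}, which concerns only
$\GL_n$ and says nothing about irreducible non-generic representations.

Let $G$ be one of the split groups $\GL_n$, $\Sp_{2n}$, $\SO_{2n+1}$, and put
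$N=n$, $2n+1$, $2n$ respectively. We call the last two groups \emph{classical}.

\begin{defn}\label{def-par}
A \emph{$p$-adic Arthur parameter} for $G$ is a family $\br=(r_j)_{j\ge1}$ of
potentially crystalline representations of $G_L$ such that
\[R=\bigoplus_j r_j\otimes(1\oplus\eps^{-1}\oplus\dots\oplus\eps^{1-j})\]
has dimension $N$ and distinct Hodge--Tate weights at each $\sigma$. If $G$ is
classical, we also require a perfect pairing $r_j\times r_j\to\eps^{j-N}$ of
sign $(-1)^{N-j}$ for each $j$, and $\det R=\eps^{-N(N-1)/2}$.
\end{defn}

The weights of $R$ define an algebraic representation $V$ of $G(L)$. The Weil
representations of the $r_j$ define an Arthur parameter, in general not
bounded. Its packet consists of parabolically induced representations $I$,
which we call \emph{attached to $\br$} (see \S\ref{ss-par}).

\begin{theorem}\label{thm-main}
There is a constant $p(n)$, independent of $L$, with the following property.
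Let $p>p(n)$, let $\br$ be a $p$-adic Arthur parameter for $G$, and let $I$ be
attached to $\br$. Then $I\otimes V$ has a non-zero $G(L)$-invariant seminorm.
If $I$ is irreducible, $I\otimes V$ has an invariant norm.
\end{theorem}

When only one $r_j$ is non-zero we obtain a criterion. Write $N=jm$, with $j$
odd if $G$ is classical. Fix a semisimple $m$-dimensional smooth representation
$W$ of the Weil group $W_L$, and integers $k_{\sigma,1},\dots,k_{\sigma,m}$
with $k_{\sigma,a+1}-k_{\sigma,a}\ge j$. If $G$ is classical, assume that
$k_{\sigma,a}+k_{\sigma,m+1-a}=N-j$, and that $W|\cdot|^{(N-j)/2}$ is
multiplicity free, self-dual of sign $(-1)^{N-j}$, and of trivial determinant.
The recipe of \S\ref{ss-par} attaches $I$ and $V$ to these data.

\begin{theorem}\label{thm-equiv}
Suppose that $p>p(n)$ and that $I$ is irreducible. The following are
equivalent:

(i) $I\otimes V$ has an invariant norm;

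(ii) there is a $p$-adic Arthur parameter whose only non-zero term $r_j$ has
semisimplified Weil representation $W$ and Hodge--Tate weights $k_{\sigma,a}$;

(iii) for every subrepresentation $W'\subset W$, assumed totally isotropic if
$G$ is classical,
\[\sum_\sigma\sum_{a=1}^{\dim W'}k_{\sigma,a}\le v_p\big((\det W')(p)\big),\]
with equality for $W'=W$ if $G=\GL_n$.
\end{theorem}

For $G=\GL_n$ and $j=1$ this is Conjecture \ref{conj} for generic $W$ without
monodromy. For $j>1$ the representations are non-generic. The simplest such
case is $m=2$, $(k_{\sigma,1},k_{\sigma,2})=(0,j)$, where $V$ is trivial:

\begin{cor}
Let $p>p(2j)$ and let $\chi_1,\chi_2$ be smooth characters of $L^\times$. An
irreducible normalized induction $(\chi_1\circ\det_j)\times(\chi_2\circ\det_j)$
of $\GL_{2j}(L)$ has an invariant norm if and only if
$v_p(\chi_1\chi_2(p))=0$ and $|v_p(\chi_1(p))|\le j[L:\Q_p]/2$.
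\end{cor}

Our norms are limits of sup norms on automorphic forms. This rests on the
following density theorem.

\begin{theorem}\label{thm-dense}
Let $m\ge5$, and let $p$ be large in terms of $m$. Let
$r:G_L\to\GL_m(\bQp)$ be potentially crystalline with distinct Hodge--Tate
weights, and suppose it has a perfect pairing $r\times r\to\eps^{-w}$ of sign
$(-1)^w$. For every $\nu\ge1$ there are a totally real field $F$, a place $v$
with $F_v=L$, and a regular algebraic essentially self-dual cuspidal
representation of $\GL_m(\mathbb A_F)$ whose Galois representation, restricted
to $G_{F_v}$, is potentially crystalline with the weights and inertial type of
$r$, and is congruent to $r$ modulo $p^\nu$ in suitable bases.
\end{theorem}

\begin{rem}
(1) We do not treat small primes, non-zero monodromy or other groups, so
Conjecture \ref{conj} is not proved in full. When several $j$ occur we prove no
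converse to Theorem \ref{thm-main}.

(2) Theorem \ref{thm-main} uses Arthur's classification \cite{Ar}, whose
remaining hypotheses are supplied by the preprints \cite{AGIKMS} and \cite{HD}.
Theorem \ref{thm-dense} does not use it.
\end{rem}

The article is organized as follows. In \S2 we define $I$ and $V$, and show that
norms pass to limits and to certain Levi subgroups.

The local core is \S3. Potential automorphy theorems require potential
diagonalizability, which the literature provides only in special weights (see
\cite{BLL} for recent progress). We prove that
$r\otimes(\theta_1\oplus\theta_2)$ is potentially diagonalizable for
\emph{every} potentially crystalline $r$, if $\theta_1,\theta_2$ are suitable
characters of large weight. The large weight leaves room to join two Kisin
modules modulo $p$ by a line. Normality of a local model lifts this line to a
connected family. The members of the family need not come from representations
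of the Galois group. But algebraic numbers are dense in $\BdR$, and so a small
perturbation of the family is crystalline over a finite extension. The use of
Kisin modules and local models to connect points is due to Kisin \cite{K3}.
Tensoring with an induced character is Harris's trick \cite{Ha}, in the form
used in \cite{BLGGT}.

In \S4 we deduce Theorem \ref{thm-dense}, using the lifting theorem of
Fakhruddin, Khare and Patrikis. In \S5 we transfer the resulting forms to a
definite group, where they give norms as in \cite{So}. This proves Theorem
\ref{thm-main}. Theorem \ref{thm-equiv} is proved in \S6.

\section{Recollections and notation}

\subsection{General notation}

Fix an isomorphism $\bQp\simeq\mathbb C$, and normalize $v_p(p)=1$. Norms and
seminorms are ultrametric. Class field theory matches uniformizers with
geometric Frobenius elements, and $|\cdot|$ is the normalized absolute value of
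$L$. For $r$ potentially crystalline, $W(r)$ is the semisimplification of its
Weil--Deligne representation. Thus $W(\eps)=|\cdot|$, and a character $r$ of
weights $h_\sigma$ is $x\mapsto W(r)(x)\prod_\sigma\sigma(x)^{-h_\sigma}$.

We write $\times$ and $\rtimes$ for normalized induction from \emph{lower}
triangular parabolic subgroups, and $\ind$ for unnormalized induction. For an
irreducible representation $\tau$ of $W_L$, the Speh representation $u(\tau,j)$
is the irreducible representation of $\GL_{j\dim\tau}(L)$ with Langlands
parameter $\tau|\cdot|^{(j-1)/2}\oplus\dots\oplus\tau|\cdot|^{(1-j)/2}$. We
write $S_j$ for the irreducible representation of $\SL_2$ of dimension $j$.

\subsection{The representations attached to a parameter}\label{ss-par}

Let $\br$ be a $p$-adic Arthur parameter, and let
$h_{\sigma,1}<\dots<h_{\sigma,N}$ be the weights of $R$. Put
$V=V_\br=\bigotimes_\sigma V_\sigma$, where $G(L)$ acts on $V_\sigma$ through
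$\sigma$, with highest weight $(i-1-h_{\sigma,i})_{1\le i\le n}$. The
infinitesimal character of $V_\sigma$ is $(\frac{N-1}2-h_{\sigma,i})_i$. Put
\[\phi_j=W(r_j)\,|\cdot|^{(N-j)/2},\qquad \psi=\bigoplus_j\phi_j\boxtimes S_j .\]
\begin{itemize}
\item[--] If $G=\GL_n$, write $\psi=\bigoplus_{i=1}^s\tau_i\boxtimes S_{j_i}$
with $\tau_i$ irreducible. Put $I=u(\tau_1,j_1)\times\dots\times u(\tau_s,j_s)$.
The central character of $I\otimes V$ is $\det R\cdot\eps^{n(n-1)/2}$, which
takes unit values.
\item[--] If $G$ is classical, write
$\psi=\bigoplus_{i=1}^s(\tau_i\oplus\tau_i^\vee)\boxtimes S_{j_i}\oplus\psi_0$,
where the $\tau_i$ are irreducible and $\psi_0$ is a multiplicity free sum of
self-dual irreducibles. Then $\psi_0$ is a bounded Arthur parameter of a group
of the same type. Choose $\pi_0$ in its packet (\cite{Ar}, Theorem 1.5.1) and
put $I=u(\tau_1,j_1)\times\dots\times u(\tau_s,j_s)\rtimes\pi_0$.
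\end{itemize}
Any choice of the $\tau_i$, of their order and of $\pi_0$ is allowed. For a
tuple $\chi=(\chi_i)$ of unramified characters, $I(\chi)$ is obtained by
replacing each $\tau_i$ by $\tau_i\chi_i$. We write $\chi\to1$ if the values of
the $\chi_i$ at a uniformizer tend to $1$ in the $p$-adic topology.

\begin{defn}
The parameter $\br$ is \emph{approximable} if, for every $I$ attached to it,
there is a sequence $\chi_\nu\to1$ such that each $I(\chi_\nu)\otimes V$ has an
invariant norm.
\end{defn}

\subsection{Two lemmas on norms}

\begin{lemma}\label{lem-limit}
If $\br$ is approximable, then $I\otimes V$ has a non-zero invariant seminorm.
\end{lemma}

\begin{proof}
Realize all the $I(\chi)$ on one space $\mathcal I$ of functions on $G(\cO_L)$,
and write $g_\chi$ for the action of $g$. For fixed $g$ and $f$, the vector
$g_\chi f$ stays in a finite-dimensional space and is a Laurent polynomial in
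$\chi$. Let $f_1,\dots,f_a$ generate $I$, and let $(v_b)$ be a basis of $V$.
Given invariant norms $\|\cdot\|_\nu$ on $I(\chi_\nu)\otimes V$, put
$q_\nu(f)=\max_b\|f\otimes v_b\|_\nu$, and scale so that $\max_iq_\nu(f_i)=1$.
Invariance gives $q_\nu(g_{\chi_\nu}f)\le C_g\,q_\nu(f)$, where $C_g$ depends
only on the matrix of $g^{-1}$ on $V$.

Let $H\subset G(\cO_L)$ be an open subgroup, with averaging operator $e_H$. The
finite-dimensional space $\mathcal I^H$ has a basis of vectors of the form
$e_Hg_1f_i$. The corresponding vectors $e_Hg_{\chi_\nu}f_i\in\mathcal I^H$
converge to this basis. Each is an average of translates of $f_i$ over a finite
set independent of $\nu$, so its value under $q_\nu$ is bounded. Hence the
$q_\nu$ are uniformly bounded on $\mathcal I^H$, and the $\|\cdot\|_\nu$ are
uniformly bounded on each finite-dimensional subspace of $\mathcal I\otimes V$.

Their limit along a non-principal ultrafilter is therefore a seminorm. It is
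non-zero by our scaling. It is invariant, because $g_{\chi_\nu}x\to g_1x$
inside a finite-dimensional space.
\end{proof}

\begin{lemma}\label{lem-levi}
Let $P=MU$ be an upper triangular maximal parabolic subgroup of $G$, with
$M=\GL_m\times G'$, and put $z=(p\cdot1_m,1)$. Let $\varsigma\ne0$ be a smooth
representation of $M(L)$ such that $z$ acts on $X=\varsigma\otimes V^U$ by a
scalar $c$. Suppose that $(\ind_{\overline P}^G\varsigma)\otimes V$ has an
invariant norm. Then $v_p(c)\ge0$. If $v_p(c)=0$, then $X$ has an
$M(L)$-invariant norm.
\end{lemma}

\begin{proof}
The functions supported on the open cell give a $P(L)$-stable subspace
$C_c^\infty(U(L))\otimes X$. For a compact open subgroup $U_0\subset U(L)$ put
$\|x\|_{U_0}=\|1_{U_0}\otimes x\|$. Then $\|gx\|_{gU_0g^{-1}}=\|x\|_{U_0}$ for
$g\in M(L)$. If $U_1\subset U_0$, then $1_{U_0}\otimes x$ is a sum of
translates of $1_{U_1}\otimes x$, so $\|x\|_{U_0}\le\|x\|_{U_1}$. Choose $U_0$
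with $zU_0z^{-1}\subset U_0$. We get
\[|c|_p\|x\|_{U_0}\le\|zx\|_{zU_0z^{-1}}=\|x\|_{U_0},\]
so $v_p(c)\ge0$. If $c$ is a unit, all the groups $z^aU_0z^{-a}$, $a\in\Z$,
give the same norm. Every compact open subgroup lies between two of them. So
$\|\cdot\|_{U_0}$ is independent of $U_0$, hence invariant.
\end{proof}

\section{Potential diagonalizability of a tensor product}

A representation is \emph{potentially diagonalizable} if, over some finite
extension, it lies on a common irreducible component of a crystalline lifting
ring with a sum of characters. This property does not depend on the lattice,
and it is preserved by duality and by de Rham twists (\cite{BLGGT}, \S1.4).

Let $K/\Q_p$ be finite, with maximal unramified subfield $K_0$, residue field
$\kappa$ and ramification index $e$. Call two de Rham characters
$\theta_1,\theta_2$ of $G_K$ a \emph{balanced pair of weight $k$} if:
\begin{itemize}
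\item[--] at each embedding $\tau$ of $K$, one has weight $0$ and the other has
weight $k$;
\item[--] among the $\tau$ above any given embedding of $K_0$, exactly half
give $\theta_1$ the weight $k$.
\end{itemize}
Both conditions persist over finite extensions of $K$.

\begin{prop}\label{prop-pd}
Let $r$ be a potentially crystalline representation of $G_K$ of dimension $m$,
with all weights in an interval of length $h$. Let $\theta_1,\theta_2$ be a
balanced pair of weight $k>4mh$. Then $r\otimes(\theta_1\oplus\theta_2)$ is
potentially diagonalizable.
\end{prop}

Twist so that the weights lie in $[0,h]$. Let $r'$ be a sum of crystalline
characters with the same weights as $r$. Choose a large coefficient field $E$,
with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. Enlarging $K$
and $E$, we may assume that $r,r',\theta_1,\theta_2$ are crystalline and
trivial modulo $\varpi$. Put $d=2m$ and
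\[\varrho_0=r\otimes(\theta_1\oplus\theta_2),\qquad
\varrho_1=r'\otimes(\theta_1\oplus\theta_2).\]
These have the same weights $\mu=(\mu_{\tau,1}\le\dots\le\mu_{\tau,d})_\tau$.
We shall place their duals in one connected crystalline family, over a finite
extension of $K$. Unadorned tensor products of rings are over $\Z_p$.

\subsection{Recollections on Kisin modules}

Let $\pi$ be a uniformizer of $K$, with minimal polynomial $\cE(u)$ over $K_0$.
For a $p$-adically complete $\cO$-algebra $C$ put
$\mathfrak S_C=(W(\kappa)\otimes C)[[u]]$. This is a product of copies of
$C[[u]]$ indexed by the embeddings $i$ of $K_0$. The Frobenius $\varphi$ is
$C$-linear, permutes the factors cyclically, and sends $u$ to $u^p$. The
$\cE$-adic completion of $K_0[u]$ is $K[[s]]$, with $s=u-\pi$. Put
\[\Delta=\big(\diag(s^{\mu_{\tau,1}},\dots,s^{\mu_{\tau,d}})\big)_\tau
\in M_d\big((K\otimes E)[[s]]\big),\qquad
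\delta=\Big(\prod_{\tau|i}(u-\tau\pi)^{\sum_a\mu_{\tau,a}}\Big)_i .\]
Fix $b$ such that $\delta$ divides $\cE^b$.

Let $Q\in M_d(\mathfrak S_C)$ have determinant $\delta$ times a unit, where $C$
is the unit ball of a reduced affinoid algebra. Put $\Phi=Q|_{u=0}$. The limit
\[\Xi=\lim_a\,Q\varphi(Q)\cdots\varphi^a(Q)\,
\varphi^a(\Phi)^{-1}\cdots\Phi^{-1}\]
converges on $|u|<1$: consecutive terms differ by a multiple of $u^{p^a}$ with
denominator $p^{O(a)}$. It satisfies $\Xi|_{u=0}=1$ and
\begin{equation}\label{eq-dwork}
Q\,\varphi(\Xi)=\Xi\,\Phi .
\end{equation}
As $Q$ is invertible on $|u|<|\pi|$, so is $\Xi$. Hence $\varphi(\Xi)$ is
invertible on $|u|\le|\pi|$, and $\Xi$ and $Q$ have the same elementary
divisors at $s=0$.

By \cite{K1}, \S\S1.2--1.3 and 2.1, a lattice in a crystalline representation
$\varrho$ of weights $\mu$ has a Kisin module, free over $\mathfrak S_\cO$ and
compatible with sums and tensor products. Its Frobenius matrix $Q$ has the
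following properties.
\begin{itemize}
\item[(K1)] $\det Q$ is $\delta$ times a unit, and $Q$ has the elementary
divisors of $\Delta$ at $s=0$.
\item[(K2)] If the lattice is trivial modulo $\varpi$, then
$\overline Q=g^{-1}\varphi(g)$ with $g\in\GL_d((\kappa\otimes\F)((u)))$.
\item[(K3)] $\Phi$ is the Frobenius matrix of $D=D_{\rm cris}(\varrho)$, and
the columns of $\Xi^{-1}$ span $\sum_as^{-a}\Fil^aD_K[[s]]$. So the rows of
$\Xi$ span the same lattice as the rows of $\Delta Y$, for some
$Y\in\GL_d(K\otimes E)$.
\end{itemize}

\subsection{A line modulo $\varpi$}

\begin{lemma}\label{lem-line}
One can choose Frobenius matrices $Q_0,Q_1$ for $\varrho_0,\varrho_1$, and a
matrix $\overline S(z)\in\GL_d((\kappa\otimes\F)[z,u^{\pm1}])$, such that
$\overline Q(z)=\overline S(z)^{-1}\varphi(\overline S(z))$, where
$\varphi(z)=z$, has the following properties:

(1) it has polynomial entries and determinant $\overline\delta$;

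(2) $\overline Q(0)=\overline Q_0$ and $\overline Q(1)=\overline Q_1$;

(3) for all $z\in\overline\F$ and all $i$, the exponents of the elementary
divisors of the $i$-th component of $\overline Q(z)$ are dominated by
$\sum_{\tau|i}\mu_\tau$.
\end{lemma}

\begin{proof}
Let $P,P'$ be Frobenius matrices for $r,r'$, and write
$\overline P=g^{-1}\varphi(g)$ and $\overline P{}'=g'^{-1}\varphi(g')$. The
equation $\varphi(g)=g\overline P$ shows that $g$ has no pole, and likewise
$g'$. The valuations $c_i$ of the components of $\det g$ satisfy
$pc_{i-1}-c_i=v_u(\det\overline P_i)\le meh$. These equations determine them,
so they are the same for $g'$. They also give $c:=\max c_i\le meh/(p-1)$.

After a change of bases, each $g_i$ and $g_i'$ is a polynomial matrix of
determinant $u^{c_i}$. Put $J=\diag(u,1,\dots,1)$. By the Smith normal form,
$g_i=a_0Ja_1J\cdots Ja_{c_i}$ with $a_l\in\SL_m(\F[u])$, and similarly for
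$g_i'$. The group $\SL_m(\F[u])$ is generated by elementary matrices, so any
two of its elements are the values at $z=0,1$ of an element of
$\SL_m(\F[z,u])$. This gives a polynomial matrix $g(z)$ with $g(0)=g$,
$g(1)=g'$ and $\det g_i(z)=u^{c_i}$.

Apply the same normalization to $\theta_1$ and $\theta_2$. Since the pair is
balanced, both Frobenius matrices reduce to $u^{ek/2}=u^{-a}\varphi(u^a)$, for
an integer $a$. Take for $Q_0,Q_1$ the tensor product matrices, and put
$\overline S(z)=u^a(g(z)\oplus g(z))$. Then (2) holds, and
$\det\overline Q(z)=\overline\delta$.

The exponents of the elementary divisors of $\overline Q(z)$ lie in
$[ek/2-c,\,ek/2+pc]$. Since $c\le meh$, $pc\le2meh$ and $k>4mh$, this interval
lies in $[eh,ek]$. In particular (1) holds. The $m$ largest entries of
$\sum_{\tau|i}\mu_\tau$ are at least $ek$, and the $m$ smallest are at most
$eh$. The two vectors have the same sum, so (3) follows.
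\end{proof}

\subsection{A connected family in characteristic zero}

Let $M(\mu)$ be the local model over $\cO$ for $\mathrm{Res}_{K/\Q_p}\GL_d$. It
is the closure of the Schubert variety of $\mu$ in the Grassmannian of lattices
along $\cE(u)=0$. It is flat and normal. Its special fibre is reduced, and is
the product over $i$ of the Schubert varieties of $\sum_{\tau|i}\mu_\tau$
(\cite{Le}, \S2.3; the hypothesis $p\nmid|\pi_1(G_{\rm der})|$ there is empty
for $\GL_d$).

\begin{lemma}\label{lem-family}
There are a connected normal $E$-affinoid algebra $A$, two $E$-points
$x_0,x_1$, an element $z\in A^\circ$ with $z(x_0)=0$ and $z(x_1)=1$, and a
matrix $Q\in M_d(\mathfrak S_{A^\circ})$, such that:

(1) $\det Q$ is $\delta$ times a unit, $Q(x_0)=Q_0$ and $Q(x_1)=Q_1$;

(2) $Q\equiv\overline Q(z)$ modulo an ideal $\mathfrak a\subset A^\circ$ which
contains $\varpi$ and is nilpotent modulo $p$;

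(3) at $s=0$ the rows of $\Xi$ span the same lattice as the rows of $\Delta Y$,
where $Y\in\GL_d((K\otimes A)[s])$, and $Y(x_0)$, $Y(x_1)$ are independent of
$s$.
\end{lemma}

\begin{proof}
Choose $l>b$ with $el>\deg_u\overline Q(z)$. Consider the matrices of
polynomials in $u$ of degree $<el$ whose determinant is $\delta$ times a
polynomial invertible modulo $\cE$. They form an affine $\cO$-scheme. Let
$\mathcal Y$ be the closed subscheme where the lattice $\Lambda$ spanned by the
columns lies in $M(\mu)$. Every lattice in $M(\mu)$ has determinant $(\delta)$
and lies between the standard lattice and $\cE^b$ times it. So its vectors of
degree $<el$ form a vector bundle on $M(\mu)$, and $\mathcal Y$ is the open
subscheme of $d$-tuples which give a basis of $\Lambda/\cE\Lambda$. Thus
$\mathcal Y$ is affine, flat and normal.

By Lemma \ref{lem-line}, the graph $Z$ of $z\mapsto\overline Q(z)$ is a
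connected closed subscheme of the special fibre of
$\mathcal Y\times\mathbb A^1$. The completion along $Z$ is connected and
normal, by excellence. So its rigid generic fibre $\mathcal T$ is connected
(\cite{dJ}, Theorem 7.4.1). It is also normal and quasi-Stein.

By Weierstrass division, $Q_a=Q_a^{\rm pol}+\cE^lT_a$ for $a=0,1$, with
$\deg Q_a^{\rm pol}<el$. The choice of $l$ gives $T_a\equiv0\pmod\varpi$. Since
$l>b$, adding a multiple of $\cE^l$ to one of our matrices multiplies it on the
right by an invertible matrix. Hence $x_a=(Q_a^{\rm pol},a)$ is a point of
$\mathcal T$. If $Q^{\rm pol}$ is the universal matrix, put
\[Q=Q^{\rm pol}+\cE^l\big((1-z)T_0+zT_1\big).\]
Then (1) and (2) hold on any affinoid of $\mathcal T$ containing $x_0,x_1$,
with $\mathfrak a$ generated by the ideal of $Z$.

The row lattice of $\Xi$ at $s=0$ defines a morphism from $\mathcal T$ to the
Schubert variety of $\mu$ over $E$. For $\gamma\in\GL_d(K\otimes E)$, consider
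the row lattices of the matrices $\Delta y\gamma$, with $y$ upper triangular
unipotent and polynomial in $s$. They form an open cell $\mathcal U_\gamma$, on
which $y$ can be chosen algebraically. By (K3), for general $\gamma$ the
lattice at $x_a$ is that of $\Delta y_a\gamma$, with $y_a$ unipotent and
independent of $s$.

Choose a function $f$ on $\mathcal T$ which vanishes outside the preimage of
$\mathcal U_\gamma$, but not at $x_0$ or $x_1$. The locus $f\ne0$ is connected,
because $\mathcal T$ is normal and connected. It is an increasing union of
affinoids, so $x_0$ and $x_1$ lie in one connected component of one of them.
Let $A$ be the algebra of that component. Over $A$ the lattice is that of some
$\Delta y\gamma$. The matrices $n_a=y_a\,y(x_a)^{-1}$ are upper triangular
unipotent, and $\Delta n_a\Delta^{-1}$ is integral. Both properties hold for
$(1-z)n_0+zn_1$. So $Y=((1-z)n_0+zn_1)\,y\gamma$ satisfies (3).
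\end{proof}

\subsection{The period matrix}

Let $\mathbf A=W(\cO_{\mathbb C_p}^\flat)$, and send $u$ to $[\pi^\flat]$. Let
$1^\flat$ be a compatible system of primitive $p$-power roots of unity, and put
$t=\log[1^\flat]$ and $\mathfrak t=[1^\flat]^{1/p}-1$. Then
$\varphi(\mathfrak t)=\xi\mathfrak t$, where $\xi$ is a unit multiple of
$\cE(u)$, and $\mathfrak t$ is a unit of $\BdR$.

Let $B=B_{\max}^+$. This is a Banach algebra with continuous actions of
$\varphi$ and $G_K$. It contains the power series in $u$ converging on
$|u|\le|\pi|$, and $\varphi(\mathfrak t)$ divides $t$ in it. For $a\ge0$ there
is the fundamental exact sequence of Banach spaces
\begin{equation}\label{eq-fund}
0\to\Q_p\to(t^{-a}B)^{\varphi=1}\to t^{-a}\BdR/\BdR\to0 .
\end{equation}
Completed tensor products with $A^\circ$ or $A$ can be computed coordinatewise
in an orthonormal $\Z_p$-basis of $A^\circ$. In particular \eqref{eq-fund}
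stays exact after applying $\ho A$. Let $\mathcal L$ be the row lattice of
$\Delta Y$ over $\BdR\ho A:=\varprojlim_a(\BdR/t^a)\ho A$.

\begin{lemma}\label{lem-period}
There is $\Omega\in M_d(B\ho A)$ with $\varphi(\Omega)=\Omega\Phi$ and
$t^b\Omega^{-1}\in M_d(B\ho A)$, whose rows span $\mathcal L$.
\end{lemma}

\begin{proof}
Let $\mathbf A_A$ be the $(p,u)$-adic completion of $\mathbf A\otimes A^\circ$,
and $\mathbf W$ the $p$-adic completion of $\mathbf A_A[1/u]$. We first solve
$\varphi(S)=SQ$ in $\GL_d(\mathbf W)$. Modulo $\mathfrak a$, the matrix
$\overline S(z)$ is a solution. The graded pieces of $\mathbf W$ for the powers
of $\mathfrak a$ are
$\mathbb C_p^\flat\ho(\mathfrak a^a/\mathfrak a^{a+1})$. On these, $1-\varphi$
is surjective: solve $y-y^p=x$ in each coordinate, taking the small root when
$|x|<1$. Suppose $\varphi(S)=(1+X)SQ$ with $X\equiv0$ modulo $\mathfrak a^a$.
Choose $X'\equiv0$ modulo $\mathfrak a^a$ with $X'-\varphi(X')\equiv X$ modulo
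$\mathfrak a^{a+1}$. Then $(1+X')S$ is a solution modulo $\mathfrak a^{a+1}$.
This process converges.

Next, $S$ has entries in $\mathbf A_A$. Indeed, suppose $S=S_0+p^aX$ with $S_0$
over $\mathbf A_A$. Then $\varphi(X)-XQ$ is over $\mathbf A_A$, since
$\mathbf W/\mathbf A_A$ has no $p$-torsion. Modulo $p$, the map $\varphi$
multiplies the minimal valuation of the coordinates of $X$ by $p$, and
multiplication by $Q$ does not decrease it. So this valuation is non-negative,
and we conclude by induction on $a$. The matrix $S'=\mathfrak t^bS^{-1}$
satisfies $\varphi(S')=(\xi^bQ^{-1})S'$, and $\xi^bQ^{-1}$ is over
$\mathbf A_A$. So $S'$ is over $\mathbf A_A$ by the same argument.

Put $\Omega=S\,\Xi$. Equation \eqref{eq-dwork} gives
$\varphi(\Omega)=\Omega\Phi$. Therefore
\[\Omega^{-1}=\varphi(\mathfrak t)^{-b}\,\Phi\,\varphi(\Xi)^{-1}\varphi(S'),\]
and $t^b\Omega^{-1}$ is over $B\ho A$. Finally $S$ is invertible over
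$\BdR\ho A$, so $\Omega$ and $\Xi$ have the same row lattice.
\end{proof}

\subsection{Proof of Proposition \ref{prop-pd}}

Let $\mathcal B$ be the $A$-module of row vectors $x\in(B\ho A)[1/t]^d$ which
satisfy $\varphi(x)=x\Phi$ and lie in $(\BdR\ho A)^d$. It is stable under
$G_K$. Its elements are the $y\Omega$, where $\varphi(y)=y$ and
$y\in(\BdR\ho A)^d\,\Omega^{-1}$. Such a $y$ has a pole of order at most $b$.
By \eqref{eq-fund}, $\mathcal B$ is thus a closed submodule of
$(t^{-b}B\ho A)^d$, and there is an exact sequence of Banach $A$-modules
\[0\to A^d\,\Omega\to\mathcal B\xrightarrow{\ \beta_Y\ }
\mathcal Q\ho_EA\to0,\qquad\beta_Y(x)=xY^{-1}.\]
Here $\mathcal Q$ is the quotient of $((\BdR/t^b)\otimes E)^d$ by the row span
of $\Delta$. This span is $G_K$-stable, since $s$ is a unit multiple of $t$. As
$\mathcal Q$ has an orthonormal basis over $E$, the map $\beta_Y$ has a
continuous $A$-linear section $\lambda$.

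The field $\overline K$ is dense in $\BdR/t^b$ \cite{Co}. So we can find a
finite extension $K'/K$ and $Y''\in M_d(K'\otimes A)$ as close to $Y$ as we
like in $M_d((\BdR/t^b)\ho A)$. Put
\[Y'=Y''+(1-z)(Y-Y'')(x_0)+z(Y-Y'')(x_1).\]
By Lemma \ref{lem-family}(3), $Y'$ is still defined over $K'\otimes A$. It is
close to $Y$, and equal to $Y$ at $x_0$ and $x_1$.

For $Y'$ close enough to $Y$, both $Y'$ and $\beta_{Y'}\lambda$ are invertible.
Then $\mathcal V=\ker\beta_{Y'}$ is free over $A$ on the rows of
\[\Omega'=\Omega-\lambda(\beta_{Y'}\lambda)^{-1}\beta_{Y'}(\Omega).\]
Since $\beta_{Y'}$ commutes with $G_{K'}$, the module $\mathcal V$ is a
continuous representation of $G_{K'}$ of rank $d$ over $A$.

At $x_a$ ($a=0,1$) we have $\Omega'=\Omega$. So the fibre $\mathcal V_{x_a}$ is
the space of solutions of $\varphi(x)=x\Phi(x_a)$ lying in $\mathcal L_{x_a}$.
By (K3) this is the space of maps
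$D_{\rm cris}(\varrho_a)\to B[1/t]\otimes E$ compatible with $\varphi$ and the
filtrations. Hence $\mathcal V_{x_a}\simeq\varrho_a^\vee|_{G_{K'}}$.

The element $\det(\Omega'\Omega^{-1})$ of $(t^{-db}B)^{\varphi=1}\ho A$ is
close to $1$, so we may assume that it is non-zero at every point $x$ of $A$.
Let $E_x$ be the residue field. The ring $B[1/t]\otimes E_x$ is a product of
domains permuted transitively by $\varphi$, so $\det\Omega'(x)$ is not a zero
divisor. The columns of $\Omega'(x)$ thus give $d$ linearly independent
equivariant maps $\mathcal V_x\to B[1/t]\otimes E_x$. So every $\mathcal V_x$
is crystalline. The coefficients of the Sen polynomial are analytic functions
of $x$ with integer values, so the Hodge--Tate weights are constant.

Enlarge $K'$ so that $G_{K'}$ acts through $1+pM_d(A^\circ)$. We obtain a map
to $A^\circ$ from the lifting ring of the trivial representation. As $A$ is
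reduced, it factors through the crystalline quotient of the given weights. The
algebra $A$ is normal and connected and has an $E$-point, so it is
geometrically irreducible. Hence $\mathcal V_{x_0}$ and $\mathcal V_{x_1}$ lie
on one irreducible component. As $\varrho_1$ is a sum of characters, this
proves the proposition. \qed

\section{Proof of Theorem \ref{thm-dense}}

We prove a version for several representations at once.

\begin{theorem}\label{thm-approx}
Let $(r_j)$ be a finite family of representations as in Theorem
\ref{thm-dense}, of dimensions $m_j\ge5$, with pairings into $\eps^{-w_j}$. Let
$p$ be large in terms of $\max m_j$, and let $\nu\ge1$. There are a totally
real field $F$, a place $v$ with $F_v=L$, and cuspidal automorphic
representations $\rho_j:G_F\to\GL_{m_j}(\bQp)$ with perfect pairings into
$\eps^{-w_j}$ of sign $(-1)^{w_j}$, such that:

(1) $\rho_j|_{G_{F_v}}$ is potentially crystalline, has the weights and
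inertial type of $r_j$, and is congruent modulo $p^\nu$ to a fixed integral
model of $r_j$;

(2) for each $F\hookrightarrow\bQp$ there is a $\sigma$ such that, for all $j$,
the weights of $\rho_j$ at this embedding are those of $r_j$ at $\sigma$;

(3) $\rho_j$ stays irreducible over every solvable extension of $F$.
\end{theorem}

\subsection{Three results that we use}

\textbf{(C)} (\cite{Cal}, Proposition 3.2.) Let $\Gamma$ be a finite group and
$F_0$ a totally real field. Suppose given homomorphisms
$G_{F_{0,v}}\to\Gamma$ at finitely many places, including the real ones. Then
there are a finite extension $F_1/F_0$ in which these places split completely,
and a surjection $G_{F_1}\to\Gamma$ inducing the given homomorphisms up to
conjugacy. Its splitting field can be taken linearly disjoint over $F_0$ from
any given finite extension.

\medskip\noindent
\textbf{(L)} (\cite{FKP}, Theorem A.) Let $H$ be $\mathrm{GSp}_m$ or
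$\mathrm O_m$, let $F$ be totally real, and let $p$ and $[F(\zeta_p):F]$ be
large in terms of $m$. Let $\overline\rho:G_F\to H(\F)$ be odd, unramified
outside $p$, and absolutely irreducible over $\widetilde F(\zeta_p)$. Here
$\widetilde F$ is the smallest extension over which $\overline\rho$ lands in
$H^0$. Fix a geometric lift of its image in $H/H^{\rm der}$. For each $v|p$ fix
a compatible regular de Rham lift $\rho_v$, and a component through $\rho_v$ of
the potentially semistable lifting ring of its type. Then $\overline\rho$ has a
geometric lift, with the fixed image in $H/H^{\rm der}$, which at each $v|p$
lies on that component and is congruent modulo $p^\nu$ to a conjugate of
$\rho_v$.

\medskip\noindent
\textbf{(P)} (\cite{BLGGT}, Theorem 4.5.1.) Consider finitely many regular
algebraic, totally odd, polarized representations of $G_F$, with $F$ totally
real, of dimensions at most $p/2-1$. Suppose that they are potentially
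diagonalizable above $p$, and residually irreducible over $F(\zeta_p)$. Then
they all become cuspidal automorphic over a totally real Galois extension of
$F$, which can be taken linearly disjoint from any given finite extension.

\subsection{The proof}

\emph{Step 1: the residual representations.} We follow \cite{EG}, Appendix A.
If $w_j$ is odd, let $H_j=\mathrm{GSp}_{m_j}$. If $w_j$ is even, twist so that
$w_j=0$ and let $H_j=\mathrm O_{m_j}$. For $E$ large, $r_j$ is conjugate to a
homomorphism into $H_j(\cO)$. Choose an odd involution $c_j\in H_j(\F)$: one of
multiplier $-1$ in the symplectic case, and of trace $0$ or $\pm1$ in the
orthogonal case.

By weak approximation and Krasner's lemma, there is a totally real field $F_0$
with $F_0\otimes\Q_p=L$ in which a chosen prime generating $\F_p^\times$ splits
completely. Then $[F_0(\zeta_p):F_0]=p-1$. Apply (C) to
$\Gamma=\prod_jH_j(\F)$, with $(\overline r_j)$ at $p$ and $(c_j)$ at infinity,
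avoiding $F_0(\zeta_p)$. We obtain representations $\overline\rho_j$ of
$G_{F_1}$.

For symplectic $j$, the product of the multiplier of $\overline\rho_j$ with
$\overline\eps^{\,w_j}$ is trivial at $p$ and at infinity. Pass to the abelian
extension cut out by these characters. It is totally real and split at $p$. It
is disjoint from $F_1(\zeta_p)$, because the multipliers are jointly surjective
and independent of $\overline\eps$. Now make a solvable totally real extension,
split at $p$ and disjoint from the field of $p$-th roots of unity, which kills
the ramification of the $\overline\rho_j$ away from $p$ (\cite{CHT}, Lemma
4.1.2). Call the resulting field $F_2$. All its completions above $p$ are $L$,
and $[F_2(\zeta_p):F_2]=p-1$. Moreover:
\begin{itemize}
\item[$(*)$] over any solvable extension of $F_2$, the image of
$\overline\rho_j$ contains the perfect group $\Sp_{m_j}(\F)$ or
$\Omega_{m_j}(\F)$, and so is absolutely irreducible.
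\end{itemize}

\emph{Step 2: lifting.} The potentially crystalline locus is a union of
components of the potentially semistable lifting ring, since both are
equidimensional of the same dimension \cite{BG}. Apply (L) with such a
component through $r_j$ at each place above $p$. As image in $H_j/H_j^{\rm der}$
take $\eps^{-w_j}$ in the symplectic case, and the quadratic character
$\det\overline\rho_j$ in the orthogonal case. We obtain geometric
representations $\rho_j$ of $G_{F_2}$ which satisfy (1) at every place above
$p$.

\emph{Step 3: potential automorphy.} Let $\mathcal K/F_2$ be a totally
imaginary quadratic extension, ramified at all places above $p$. Let $h$ bound
the differences between weights of each $r_j$, and take $k>4h\max m_j$. Choose
an algebraic Hecke character $\theta$ of $\mathcal K$ with weights $\{0,k\}$ at
each conjugate pair of embeddings. After a twist of finite order,
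$\overline\theta/\overline\theta{}^c$ is ramified at some place not above $p$.
Consider
\[\rho_j\otimes\Ind_{\mathcal K}^{F_2}\theta .\]
It is regular, because $k>h$. It is polarized and totally odd, as a tensor
product of two such representations. Over $\mathcal K(\zeta_p)$, the
representations $\overline\rho_j\overline\theta$ and
$\overline\rho_j\overline\theta{}^c$ are irreducible by $(*)$, and are
distinguished by their ramification. So it is residually irreducible over
$F_2(\zeta_p)$.

Let $w|p$ be a place of $\mathcal K$. Since $\mathcal K_w/L$ is ramified, two
conjugate embeddings of $\mathcal K_w$ agree on its maximal unramified
subfield. So $\theta,\theta^c$ is a balanced pair at $w$. By Proposition
\ref{prop-pd}, our representation is potentially diagonalizable above $p$.

By (P), all the $\rho_j\otimes\Ind\theta$ become automorphic over a totally
real Galois extension $F_3/F_2$. We take $F_3$ disjoint from the compositum of
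$\mathcal K$ and the splitting fields of the $\overline\rho_j$. By
\cite{BLGGT}, Lemma 4.2.2, $\rho_j\otimes\theta$ is automorphic over
$\mathcal KF_3$. Hence so is $\rho_j$.

\emph{Step 4: descent.} Let $F\subset F_3$ be the decomposition field over
$F_2$ of a place above $p$, and $v$ the induced place of $F$. Then $F_v=L$, and
$\mathcal KF_3/F$ is solvable. By $(*)$ and solvable descent (\cite{BLGGT},
Lemma 2.2.2), each $\rho_j|_{G_F}$ is cuspidal automorphic. Properties (1) and
(2) follow from Step 2, and (3) from $(*)$ and the choice of $F_3$. \qed

\section{Proof of Theorem \ref{thm-main}}

If $I$ is irreducible then so is $I\otimes V$, and a non-zero invariant
seminorm on it is a norm. By Lemma \ref{lem-limit}, it therefore suffices to
show that every parameter is approximable.

\subsection{The proof: a special case}

\begin{prop}\label{prop-special}
Let $G$ be classical and $p$ large in terms of $N$. If every non-zero $r_j$ has
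dimension at least $5$, then $\br$ is approximable.
\end{prop}

\begin{proof}
For each $\nu$, apply Theorem \ref{thm-approx} to the non-zero $r_j$, with
$w_j=N-j$. Let $\Pi_j$ be the self-dual unitary cuspidal representation
corresponding to $\rho_j$. By \cite{Ca1} and \cite{Ca2}, $\Pi_{j,v}$ is
tempered, with Langlands parameter
\[\phi_j^{(\nu)}=W(\rho_j|_{G_{F_v}})\,|\cdot|^{(N-j)/2}.\]

\emph{The global parameter.} The infinitesimal character of $\Pi_j$ is regular
and lies in $\frac{N-j}2+\Z$. So its archimedean parameters, and hence $\Pi_j$
itself, are self-dual of sign $(-1)^{N-j}$. Let $\omega_j$ be the central
character of $\Pi_j$, and put $\eta=\prod_j\omega_j^j$. If $G=\SO_{2n+1}$ then
$\eta=1$. If $G=\Sp_{2n}$, then $\eta$ is quadratic, and trivial at $v$ by the
condition on $\det R$ and the congruence (1). In this case we twist by $\eta$
one $\Pi_j$ with $j\dim r_j$ odd. This makes $\eta=1$ and changes nothing at
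$v$. Now $\Psi=\boxplus_j\,\Pi_j\boxtimes S_j$ is a discrete global Arthur
parameter for $G$. By (2), its infinitesimal character at each real place is
that of some $V_\sigma$.

\emph{The multiplicity formula.} We claim that $\pi\otimes V$ has an invariant
norm for every $\pi$ in the local packet of $\Psi_v$. We remove the signs in
the multiplicity formula by base change, a device mentioned in \cite{Ta}. Let
$\Sigma$ consist of $v$, the real places, and the places where some $\Pi_j$
ramifies. Let $F'/F$ be a biquadratic extension in which $\Sigma$ splits
completely. By (3), the base changes of the $\Pi_j$ are cuspidal. They define a
discrete parameter $\Psi'$ over $F'$.

Arthur's character $\epsilon_{\Psi'}$ is built from symplectic
Rankin--Selberg root numbers. Each of these is a product of local signs. The
signs are $1$ away from $\Sigma$, and above $\Sigma$ each is repeated four
times. So $\epsilon_{\Psi'}=1$.

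Since $[F':\Q]$ is even, $G$ has a rigid inner twist $\mathbf G$ over $F'$
which is trivial at all finite places and is the same compact twist at all real
places (\cite{Ka}; \cite{Ta}, \S3.1). We use a Whittaker datum pulled back from
$F$. Ta\"ibi \cite{Ta} proves Arthur's multiplicity formula for $\mathbf G$: a
tensor product of members of the local packets of $\Psi'$ is automorphic if the
product of their characters is $\epsilon_{\Psi'}$. These are characters of a
finite group of exponent dividing $4$. At a real place, the packet consists of
the finite-dimensional representation with the given infinitesimal character.

Take the same member at the four places above each place of $\Sigma$, and take
$\pi$ above $v$. Elsewhere take the unramified member, whose character is
trivial. The product of the characters is a fourth power, hence trivial. So we
obtain an automorphic representation $\Pi$ of $\mathbf G$.

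View the self-dual algebraic representation $\Pi_\infty$ as a representation of
$\mathbf G(F'\otimes\Q_p)$ through $\mathbb C\simeq\bQp$. As in \cite{So},
$\Pi_f\otimes\Pi_\infty$ embeds equivariantly in the continuous $\bQp$-valued
functions on the compact space
$\mathbf G(F')\backslash\mathbf G(\mathbb A_{F',f})$. Restrict to one factor
$G(L)$ above $v$. The sup norm then gives an invariant norm on $\pi\otimes V$,
as claimed.

\emph{Convergence.} The traces of the Weil--Deligne representation are
functions on the generic fibre of Kisin's potentially crystalline lifting ring
\cite{K2}. So, by (1), the traces of $\phi_j^{(\nu)}$ tend to those of
$\phi_j$, and the restrictions to inertia agree. Semisimple representations of
a given inertial type are parametrized by a product of symmetric powers of
$\mathbb G_m$. By continuity of roots, $\phi_j^{(\nu)}$ is thus obtained by
twisting each irreducible constituent of $\phi_j$ by an unramified character
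tending to $1$.

For large $\nu$, self-duality of $\phi_j^{(\nu)}$ pairs the twists of a
constituent $\tau$ with the inverse twists of $\tau^\vee$. If $\tau$ is
self-dual and $\chi$ is close to $1$, then $\tau\chi$ is self-dual only for
$\chi=1$. So the twists of a self-dual $\tau$ fall into dual pairs, with one
untwisted copy left over exactly when $\tau$ has odd multiplicity. Therefore
\[\Psi_v=\bigoplus_i\big(\tau_i\chi_{\nu,i}\oplus(\tau_i\chi_{\nu,i})^\vee\big)
\boxtimes S_{j_i}\ \oplus\ \psi_0,\qquad\chi_\nu\to1 .\]
This parameter is bounded. So $I(\chi_\nu)$ is unitary, and is a direct sum of
members of the packet of $\Psi_v$ (\cite{Ar}, \S2.4). By the claim,
$I(\chi_\nu)\otimes V$ has an invariant norm.
\end{proof}

\subsection{The general case}

Let $\br$ be a parameter for a classical group $G$, where we allow $G=\SO_1$.
Let $\bs=(s_j)$ be a parameter for $\GL_m$, with associated $m$-dimensional
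representation $R_\bs$. Let $G^+$ be the classical group with Levi subgroup
$M=\GL_m\times G$, so that $N^+=N+2m$. Put
\[r_j^+=s_j\ \oplus\ r_j\eps^{-m}\ \oplus\ s_j^\vee\eps^{j-N^+}.\]
Then $R^+=R_\bs\oplus R\eps^{-m}\oplus R_\bs^\vee\eps^{1-N^+}$. Assume that, at
each $\sigma$, the weights of $R_\bs$ are smaller than those of the other two
summands. Then $\br^+$ is a parameter for $G^+$.

\begin{lemma}\label{lem-pad}
If $\br^+$ is approximable, so are $\bs$ and $\br$.
\end{lemma}

\begin{proof}
Let $I_\bs$ and $I_\br$ be attached to $\bs$ and $\br$, and let $P=MU$. The
formula for highest weights gives $V_{\br^+}^U=V_\bs\boxtimes V_\br$. The
modulus of $P$ is $|\det|^{N^+-m}$ on $\GL_m$. So
\[I^+=\ind_{\overline P}^{G^+}(I_\bs\boxtimes I_\br)
=I_\bs|\det|^{(N^+-m)/2}\rtimes I_\br\]
is attached to $\br^+$, and
$I^+(\chi',\chi'')=\ind_{\overline P}^{G^+}(I_\bs(\chi')\boxtimes I_\br(\chi''))$.
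For $\chi'$ close to $1$, the central character of $I_\bs(\chi')\otimes V_\bs$
takes unit values. By Lemma \ref{lem-levi}, an invariant norm on
$I^+(\chi',\chi'')\otimes V_{\br^+}$ then gives one on
$(I_\bs(\chi')\otimes V_\bs)\boxtimes(I_\br(\chi'')\otimes V_\br)$. Restrict it
to each factor.
\end{proof}

Let $G$ be classical. For each $j$ with $r_j\ne0$, let $s_j$ be a sum of three
powers of $\eps$, and put $s_j=0$ otherwise. Choose the exponents large and far
apart. Then $\br^+$ is a parameter, its non-zero terms have dimension at least
$7$, and $N^+\le7N$. By Proposition \ref{prop-special} and Lemma
\ref{lem-pad}, $\br$ is approximable once $p$ is large in terms of $N$.

Let $G=\GL_n$. Twisting all the $r_j$ by $\eps^a$ twists $I(\chi)\otimes V$ by
the unit-valued character $\eps^a\circ\det$. So we may assume that the weights
of $\br$ are very negative. Then $\br$ can play the role of $\bs$ above, with
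classical factor $\SO_1$ and $G^+=\SO_{2n+1}$. We conclude by the classical
case and Lemma \ref{lem-pad}. \qed

\section{Proof of Theorem \ref{thm-equiv}}

The implication (ii)$\Rightarrow$(i) is Theorem \ref{thm-main}. The other two
hold for every $p$.

\subsection{Proof of (i)$\Rightarrow$(iii)}

Let $W'\ne0$ be as in (iii), of dimension $a$. Since $I$ is irreducible, it is
unchanged if we permute the factors $u(\tau_i,j)$ or, in the classical case,
replace some $\tau_i$ by $\tau_i^\vee$. So we may assume that
$W'|\cdot|^{(N-j)/2}$ is the sum of the first few $\tau_i$. Write
$I=\ind_{\overline P}^G\varsigma$, where $M=\GL_{ja}\times G'$. The modulus of
$P$ is $|\det|^{N-ja}$ on $\GL_{ja}$. So the element $z$ of Lemma
\ref{lem-levi} acts on $\varsigma$ by
\[(\det W')(p)^j\,|p|^{ja(N-j)/2-ja(N-ja)/2}
=(\det W')(p)^j\,|p|^{j^2a(a-1)/2}.\]
The highest weight of $V_\sigma$ equals $(i-1)j-k_{\sigma,i}$ on the $i$-th
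block of $j$ coordinates. So $z$ acts on $V^U$ by the power of $p$ with
exponent
\[\sum_\sigma\Big(\frac{j^2a(a-1)}2-j\sum_{i\le a}k_{\sigma,i}\Big).\]
Since $v_p(|p|)=-[L:\Q_p]$, the scalar $c$ of Lemma \ref{lem-levi} has
valuation
\[j\Big(v_p\big((\det W')(p)\big)-\sum_\sigma\sum_{i\le a}k_{\sigma,i}\Big).\]
The lemma gives the inequality. If $G=\GL_n$ and $W'=W$, then $z$ is central,
so $c$ is a unit and equality holds. \qed

\subsection{Proof of (iii)$\Rightarrow$(ii)}

For $G=\GL_n$, Hu's theorem (\cite{Hu}, Theorem 1.2, with trivial monodromy)
provides an admissible filtered module with the required invariants. By
\cite{CF} it comes from a potentially crystalline representation $r_j$.

Let $G$ be classical. Let $D$ be the $\varphi$-module with descent data
corresponding to $W$. It has a perfect pairing into
$D_{\rm cris}(\eps^{j-N})$. A filtration on $D$ compatible with the descent
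data is a filtration on each of the $m$-dimensional spaces $D_\sigma$. As $j$
is odd, these spaces are symplectic, or orthogonal of odd dimension. In both
cases a general self-dual complete flag is transverse to a given isotropic
subspace. As $W$ is multiplicity free, $D$ has finitely many subobjects. So we
may choose self-dual complete flags transverse to all the isotropic ones. Give
them the jumps $k_{\sigma,a}$. An isotropic subobject $D'$ of rank $a$ then has
jumps $k_{\sigma,1},\dots,k_{\sigma,a}$, and (iii) says that
$t_H(D')\le t_N(D')$.

Self-duality gives $t_H(D)=t_N(D)$. Suppose $D$ is not admissible. Then the
first step $D'$ of its Harder--Narasimhan filtration for $t_H-t_N$ is
semistable of positive slope. The target of the map
$D'\to D'^\vee\otimes D_{\rm cris}(\eps^{j-N})$ is semistable of negative
slope, so this map is zero. Thus $D'$ is isotropic, which contradicts
$t_H(D')>t_N(D')$.

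Hence $D$ is admissible. By \cite{CF} it comes from a potentially crystalline
$r_j$, which inherits the pairing. The condition on $\det R$ holds because both
sides have the same Hodge--Tate weights and the same Weil character. \qed

\end{document}
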